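\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}

\title{{\bf Closed strongly positive currents are Ahlfors currents}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Ahlfors currents of bidimension $(k,k)$ in a compact
K\"ahler manifold are exactly the closed strongly positive currents of
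mass one. A single holomorphic map from a Stein manifold of dimension
$k$ produces all of them. Thus Demailly's conjecture on the
approximation of positive currents by effective cycles, which is false,
becomes true in every dimension once a negligible boundary is allowed.
More generally, we approximate every strongly positive normal current by
holomorphic images of strongly pseudoconvex domains, with no loss in the
volume of the boundary.
\end{abstract}

AMS: 32U40, 32C30, 32H30, 32Q15.

\section*{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension
$n$, and let $1\le k\le n$. Take a connected open complex manifold $V$
of dimension $k$, a proper $C^1$ function $\tau:V\to[0,+\infty)$ with
isolated critical points, and a holomorphic map $f:V\to X$ which is
nondegenerate, i.e.\ of generic rank $k$. Put $V(r)=\{\tau<r\}$.
Following de Th\'elin \cite{DT}, we call {\it Ahlfors current} a closed
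current of the form
$$T=\lim_{j\to\infty}\frac{f_*[V(r_j)]}{\vol(f(V(r_j)))},
\qquad r_j\to+\infty .$$
Volumes are Riemannian and take multiplicities into account.

De Th\'elin \cite{DT} and Burns--Sibony \cite{BS} gave growth conditions
on $f$ under which such currents exist. We solve here the inverse
problem: which currents are Ahlfors currents? An Ahlfors current has
mass $\|T\|=\langle T,\omega^k/k!\rangle$ equal to $1$. It is also
{\it strongly positive}: it is nonnegative on every $(k,k)$-form which
is nonnegative on complex $k$-planes. We will see that there is no other
condition.

When the sets $V(r)$ are required to be discs, there are other
conditions. For instance, Duval \cite{Du} showed that a curve charged by
$T$ is then rational or elliptic. The set of currents obtained from
discs is studied in \cite{HX}, \cite{Ca2} and \cite{CFX}.

For subvarieties without boundary, the question is a conjecture of
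Demailly \cite{De1}. It predicts that on a projective manifold a closed
strongly positive current, with class in the real span of the Hodge
classes, is a limit of effective real cycles. Demailly proved this in
codimension one and showed that it implies the Hodge conjecture. Babaee
and Huh \cite{BH} disproved it for $k=2$, $n=4$, by means of the Hodge
index theorem. Adiprasito and Babaee \cite{AB} extended the
counterexample to $2\le k\le n-2$. Our results show that this
obstruction disappears when a small boundary is allowed, even a strongly
pseudoconvex one. So does the condition on the class.

From now on $X$ need not be compact. A {\it piece} is a pair $(D,f)$ of
the following kind. The set $D=\{\rho\le0\}$ is a compact subset, not
necessarily connected, of a complex manifold of dimension $k$. The
function $\rho$ is smooth and strictly plurisubharmonic (psh) near $D$,
and $0$ is a regular value. The map $f$ is holomorphic from a
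neighbourhood of $D$ to $X$, and nondegenerate on each component.

The boundary of a piece is tangent to real hyperplanes of complex
$k$-planes. For a real form $\eta$ of degree $2k-1$, let $|\eta|_k$ be
the pointwise supremum of $\eta$ on the unit $(2k-1)$-vectors of these
hyperplanes. It only involves the components of bidegrees $(k,k-1)$ and
$(k-1,k)$, and is a norm on them. For a real current $T$ of bidimension
$(k,k)$ with compact support, put
$$\|dT\|=\sup\{\langle T,d\eta\rangle\ :\ \eta\mbox{ smooth},\
|\eta|_k\le1\}.$$
This is equivalent to the usual mass of $dT$, and it is lower
semicontinuous in $T$. Stokes' formula gives
$\|df_*[D]\|\le\vol(f(\partial D))$.

All our results come from the following inequality.

\begin{theorem}\label{ineq}
Let $\alpha$ be a continuous real $(k,k)$-form on a K\"ahler manifold
$X$. Suppose that $\int_Df^*\alpha\le\vol(f(\partial D))$ for every
piece $(D,f)$. Then
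$$\langle T,\alpha\rangle\le\|dT\|$$
for every strongly positive current $T$ of bidimension $(k,k)$ with
compact support.
\end{theorem}

By duality, in the manner of Sullivan \cite{Su} and Harvey--Lawson
\cite{HL}, we deduce an approximation theorem.

\begin{theorem}\label{approx}
Let $T\ne0$ be a strongly positive current of bidimension $(k,k)$ with
compact support in a K\"ahler manifold $X$, such that
$\|dT\|<+\infty$. There are pieces $(D_j,f_j)$, with images in any given
neighbourhood of $\supp T$, and numbers $c_j>0$, such that
$$c_jf_{j*}[D_j]\to T,\qquad c_j\vol(f_j(D_j))\to\|T\|,\qquad
c_j\vol(f_j(\partial D_j))\to\|dT\| .$$
\end{theorem}

This is a holomorphic counterpart of Federer's approximation of normal
currents by polyhedral chains \cite[4.2.24]{Fe}. Polyhedral
approximation leads to chains which are only nearly complex (see
\cite{Ca1} for $k=1$). For closed currents we obtain the announced
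characterization.

\begin{theorem}\label{ahlfors}
Let $X$ be a compact connected K\"ahler manifold and $1\le k\le\dim X$.
There are a connected Stein manifold $V$ of dimension $k$, a smooth
strictly psh Morse exhaustion $\tau:V\to[0,+\infty)$ and a nondegenerate
holomorphic map $f:V\to X$ with the following property. For every closed
strongly positive current $T$ of bidimension $(k,k)$ and mass $1$, there
is a sequence $r_j\to+\infty$ such that
$$\frac{f_*[V(r_j)]}{\vol(f(V(r_j)))}\to T
\qquad\mbox{and}\qquad
\frac{\vol(f(\partial V(r_j)))}{\vol(f(V(r_j)))}\to0 .$$
\end{theorem}

The boundary cannot be dispensed with, by \cite{BH}. One cannot take
$V=\Cc^k$ in general, since $X$ may be hyperbolic. We do not claim that
the sets $V(r_j)$ are connected, and we do not know what happens when
$X$ is only hermitian.

Here is the idea of the proof. A smooth current $T$ is nearly a sum of
weighted leaves of local holomorphic foliations. The boundaries of these
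leaves cancel on average, but not individually. We insert thin
holomorphic walls, built from the Weierstrass function $\sigma$, which
carry the boundary from one foliation to another. The parallelogram law
shows that these walls account for all the cancellations. After cutting
and pasting we have a map which is almost holomorphic, and we replace it
by a holomorphic one at a small cost in boundary. This last step uses
two known tools: Donaldson's approximately holomorphic sections
\cite{Do}, and a regularizing kernel in the spirit of Dinh and Sibony
\cite{DS1}, \cite{DS2}.

The article has three parts. Theorem \ref{ineq} is proved in the first,
and Theorems \ref{approx} and \ref{ahlfors} in the second. The third
treats two particular cases: projective manifolds, and linear
isoperimetric inequalities.

\section{Proof of the inequality}

Throughout this part $\alpha$ satisfies the hypothesis of Theorem
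\ref{ineq}. We put $p=n-k$ and $dd^c=\frac i\pi\partial\db$. Functions
are integrated against the Riemannian volume, and $\Ee$ denotes
expectation.

\subsection{Powers of a K\"ahler form}

The first lemma makes a K\"ahler manifold Stein by removing a set of
small perimeter. This set is a tube around the zeros of a section of
Donaldson's type \cite{Do}. See \cite{Gi} for complements of such zero
sets, and \cite{Po} for the use of irrational classes, which goes back
to Laeng.

\begin{lemma}\label{stein}
Let $(Y,\theta)$ be a K\"ahler manifold, $Y'\Subset Y$ an open set and
$A,\delta>0$. There is a smooth function $\rho>0$ on $Y'$ such that
$$\int_{Y'}(\rho+|d\rho|)<\delta\qquad\mbox{and}\qquad
i\partial\db\rho\ge A\theta\ \mbox{ on }\{\rho<A\}.$$
\end{lemma}

\begin{proof}
We work in a neighbourhood of $\overline{Y'}$ of finite topological
type. Write the class of $\theta/2\pi$ as a real combination of integral
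classes, and apply Dirichlet's approximation theorem to the
coefficients. We get $a\in(0,1]$ and, for infinitely many integers $N$,
a closed real $2$-form $\gamma$ such that $(N\theta+\gamma)/2\pi$ has
integral class and $\|\gamma\|_{C^2}\le CN^{-a}$ near $\overline{Y'}$.
So there is a hermitian line bundle with a unitary connection $\nabla$
such that $i\nabla^2=N\theta+\gamma$.

Around each $y\in\overline{Y'}$ take a coordinate ball of fixed size on
which $\theta=i\partial\db\varphi$, with $\varphi$ comparable to
$|z|^2$. On this ball $\gamma=d\gamma_1$, with
$|\gamma_1|\le CN^{-a}|z|$ and $\|\gamma_1\|_{C^1}\le CN^{-a}$. In a
suitable unitary frame,
$$\nabla=d+\tfrac N2(\db\varphi-\partial\varphi)-i\gamma_1 .$$
Let $s_y$ be the section $e^{-N\varphi/2}$ multiplied by a fixed
cut-off. Where the cut-off equals $1$ we have
$\nabla^{0,1}s_y=-i\gamma_1^{0,1}s_y$. Elsewhere $s_y$ and its
derivatives are exponentially small.

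Put $s=c\sum\zeta_ys_y$. Here $y$ runs through a maximal
$N^{-1/2}$-separated subset of $\overline{Y'}$, the $\zeta_y$ are
independent and uniform in the unit disc, and $c>0$ is a small constant.
Summing the Gaussian bounds, we get on $Y'$
$$|s|\le1,\quad|\nabla s|\le CN^{1/2},\quad
|\nabla^{0,1}s|\le CN^{-a-1/2},\quad|\nabla\nabla^{0,1}s|\le CN^{-a}.$$
At each point of $Y'$ one of the $|s_y|$ is bounded below. Hence, at
this point, the probability that $|s|<t$ is at most $Ct^2$.

Where $s\neq0$, write $\nabla s=(\Gamma'+\Gamma'')s$ with $\Gamma'$ of
bidegree $(1,0)$ and $\Gamma''$ of bidegree $(0,1)$. Then
$\partial\log|s|^2=\Gamma'+\overline{\Gamma''}$, so that
$$-i\partial\db\log|s|^2=N\theta+\gamma-i\,d\Gamma''
+i\,d\overline{\Gamma''},\qquad|d\Gamma''|\le CN^{-a}|s|^{-2}.$$
Put $\eps=N^{-1/2-a/4}$ and $u=-\log|s|$. For large $N$ we get
$i\partial\db u\ge N\theta/4$ on $\{|s|\ge\eps\}$.

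Fix a smooth nondecreasing function $m$, with $m(t)=t$ for $t\le A$ and
$m$ constant for $t\ge2A$. Define
$$\rho=m(N^{-3/4}u+A\eps e^u).$$
This function is positive. It is constant on $\{|s|\le\eps/2\}$, hence
smooth. On $\{\rho<A\}$ we have $|s|>\eps$, and so
$i\partial\db\rho\ge N^{1/4}\theta/4$. Finally,
$$\rho+|d\rho|\le CN^{-1/4}|s|^{-1}
+CN^{-a/4}|s|^{-2}\,{\bf1}_{\{|s|\ge\eps/2\}} .$$
At each point the expectation of the right side is
$O(N^{-1/4}+N^{-a/4}\log N)$. For large $N$, some choice of the
$\zeta_y$ is therefore suitable.
\end{proof}

Now let $(Y,\theta)$ be a K\"ahler manifold of dimension $k+n$ and
$g:Y\to X$ a holomorphic submersion. Then
$\vol_g=g^*\omega^k\wedge\theta^n/k!$ is a volume form. We define a
euclidean seminorm on real covectors $b$ by
$$|b|_g^2\;g^*\omega^k\wedge\theta^n=2k\,i\,b^{1,0}\wedge b^{0,1}
\wedge g^*\omega^{k-1}\wedge\theta^n .$$

\begin{lemma}\label{power}
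For every smooth function $w\ge0$ with compact support in $Y$,
$$\int_Yw\,g^*\alpha\wedge\theta^n\le\int_Y|dw|_g\vol_g .$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{stein} on a neighbourhood of $\supp w$, with
$A>\max w$ and $A\theta>i\partial\db w$. Put $w_1=w-\rho$. The set
$\{w_1\ge0\}$ is compact, and $-w_1$ is strictly psh near it. So the
sets $Y_t=\{w_1>t\}$, $t>0$, are Stein.

Let $w_2=m(w_1)$, where $m$ is smooth, $m(t)=0$ for $t\le\delta$,
$0\le m'\le1$ and $m(t)\ge t-2\delta$. The support of $w_2$ lies in that
of $w$, where $|w-w_2|\le\rho+2\delta$ and
$|dw_2|_g\le|dw|_g+C|d\rho|$. As $\delta$ is arbitrary, it suffices to
prove the lemma for $w_2$.

Let $W$ be a closed complex submanifold of dimension $k$ of
$U=Y_{\delta/2}$. Components on which $g$ is degenerate contribute
nothing below, and we discard them. For almost every $t\ge\delta$, the
pair $(W\cap\{w_1\ge t\},g)$ is a piece. We integrate the hypothesis on
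$\alpha$ against $m'(t)\,dt$. The coarea formula gives
$$\int_Ww_2\,g^*\alpha\le\int_W|dw_2|,$$
where norm and volume are those of $g^*\omega$ on $W$. As in \cite{DT},
we bound this by a quadratic expression. Take $\eps>0$, put
$\lambda=|dw_2|_g+\eps$, and let $\xi:U\to[0,1]$ be a cut-off equal to
$1$ on $\supp w_2$. From $2x\le x^2/\lambda+\lambda$ we get
\begin{equation}\label{linear}
\int_Ww_2\,g^*\alpha\le\frac1{2\,k!}\int_W\Big(\frac{2k}\lambda\,
i\partial w_2\wedge\db w_2\wedge g^*\omega^{k-1}
+\lambda\xi\,g^*\omega^k\Big).
\end{equation}
Both sides are integrals of continuous forms with compact support which
do not depend on $W$.

We claim that $\theta^n$ is, on $U$, a weak limit of positive averages
of currents $[W]$. Take $0<t<t'<\delta/2$ with $t$ a regular value of
$w_1$. The space $H^2(Y_t,\Rr)$ has finite dimension. As $Y_t$ is Stein,
it is spanned by curvature forms of holomorphic line bundles. So an
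arbitrarily small perturbation of $\theta$ on $Y_{t'}$ is a K\"ahler
form with rational class. By the $dd^c$-lemma on Stein manifolds, we may
thus suppose that $\theta$ is the curvature form of a hermitian
holomorphic line bundle on $Y_{t'}$. The $L^2$ estimates give finite
families $(s_j)$ of holomorphic sections of its $N$-th powers such that
$N^{-1}\log\sum|s_j|^2\to0$ uniformly on $U$ (see \cite[\S3]{De2},
\cite{Ti}). Let $\Phi_N$ be the associated maps to projective spaces.
Since the potentials converge uniformly,
$N^{-n}\Phi_N^*\omega_{FS}^n\to\theta^n$. By Crofton's formula,
$\Phi_N^*\omega_{FS}^n$ is the average of the $[\Phi_N^{-1}(H)]$ over
linear subspaces $H$ of codimension $n$. Almost all of these are
transverse to $\Phi_N$, which proves the claim.

So (\ref{linear}) holds with $\theta^n$ in place of $[W]$. Its right
side is then at most $\int\xi(|dw_2|_g+\eps)\vol_g$. We let $\eps\to0$.
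\end{proof}

\subsection{Almost holomorphic maps}\label{kernel}

Fix a compact set $K\subset X$. Let $\pi:\Pp(TX\oplus\Cc)\to X$ be the
fibrewise compactification of $TX$. For $C_0$ large, the form
$$\Theta_0=\tfrac12dd^c\log(1+|y|^2)+C_0\pi^*\omega,\qquad y\in TX,$$
extends to a K\"ahler form over a neighbourhood of $K$. The integral of
$\Theta_0^n$ on each fibre is $1$. Given $\delta>0$, there is a smooth
function $\beta:TX\to[0,1]$, with support in some $\{|y|<R\}$, such that
\begin{equation}\label{beta}
\int_{\pi^{-1}(x)}(1-\beta+|d\beta|_{\Theta_0})\,\Theta_0^n\le\delta
\qquad(x\in K).
\end{equation}
Indeed, take a fixed cut-off function of $|y|/R$. The integrand is
$O(R)$, and it vanishes outside a set of volume $O(R^{-2})$.

Near the diagonal of $X\times X$, consider the closed form
$$\Theta_\eps=\tfrac12dd^c\log\big(1+\eps^{-2}\dist(x,x')^2\big)
+C_0\pr_1^*\omega .$$
For $x$ near $K$, we identify $\{|y|\le R\}$ with
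$\{\dist(x,x')\le R\eps\}$ by putting $x'=\exp_x(\eps y)$. Then
$\pr_1=\pi$, and:

\medskip\noindent
$(*)$ {\it As $\eps\to0$, the complex structure of $X\times X$, the form
$\Theta_\eps$ and the map $\pr_2$ converge smoothly on $\{|y|\le R\}$ to
the complex structure of $TX$, to $\Theta_0$ and to $\pi$.}

\medskip\noindent
Indeed, in a chart, $(x,(x'-x)/\eps)$ are holomorphic coordinates on
$X\times X$. In these coordinates the identification is
$(x,y)\mapsto(x,y+O(\eps))$, with all derivatives. Moreover
$\eps^{-2}\dist(x,x')^2=|y|^2$.

Let $(M,\omega_M)$ be a K\"ahler manifold of dimension $k$, not
necessarily connected or complete. The {\it defect} of a smooth map
$f:M\to X$ is
$$\df(f)=\sup_M\big(|\db f|+|(\nabla df)^{1,1}|
+|f^*\omega-\omega_M|\big).$$
It vanishes for holomorphic isometric immersions. It is essential that
the next lemma be uniform in $M$.

\begin{lemma}\label{almost}
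For every compact set $K\subset X$ and every $\delta>0$, there is
$\delta'>0$ with the following property. If $f(M)\subset K$ and
$\df(f)\le\delta'$, then
\begin{equation}\label{main}
\int_M\chi f^*\alpha\le(1+\delta)\int_M|d\chi|+\delta\int_M\chi
\end{equation}
for every smooth function $\chi\ge0$ with compact support in $M$.
\end{lemma}

\begin{proof}
Choose $\beta$ and $R$ as in (\ref{beta}). Put
$$Y=\{(z,x')\in M\times X:\dist(f(z),x')<R\eps\},$$
$F(z,x')=(f(z),x')$ and $g(z,x')=x'$. Thus $g$ is a holomorphic
submersion. On $Y$ we have the closed $(1,1)$-form
$$\theta=\tfrac12dd^c\log\big(1+\eps^{-2}\dist(f(z),x')^2\big)
+C_0\omega_M .$$
For fixed $\eps$, the chain rule gives
$\theta-F^*\Theta_\eps=O(\df(f))$, uniformly in $M$ and $f$.

The map $df_z$ differs by $O(\df(f))$ from a unitary map of $T_zM$ onto
a complex $k$-plane $\Pi\subset T_{f(z)}X$. This unitary map and the
identity of $T_{x'}X$ identify $T_{(z,x')}Y$ with the subspace
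$E=d\pi^{-1}(\Pi)$ of the tangent space of $TX$ at $F(z,x')$. Take first
$\eps$ and then $\delta'$ small. By $(*)$, the complex structure of $Y$
and the forms $\theta$, $g^*\omega$, $g^*\alpha$, $d(\beta\circ F)$ are
then as close as we wish to the restrictions to $E$ of the complex
structure of $TX$ and of $\Theta_0$, $\pi^*\omega$, $\pi^*\alpha$,
$d\beta$. This holds uniformly in $M$, $f$ and $(z,x')$. In particular
$\theta$ is K\"ahler.

On $E$, the forms $\pi^*\omega^k\wedge\Theta_0^n$ and
$\pi^*\alpha\wedge\Theta_0^n$ are the products of $\omega^k|_\Pi$ and
$\alpha|_\Pi$ with the restriction of $\Theta_0^n$ to the fibre. The
seminorm attached to $(\Theta_0,\pi)$ on $E$ satisfies
$|\pi^*b|_\pi=|b|$ for covectors $b$ on $\Pi$. It also satisfies
$|\cdot|_\pi\le C|\cdot|_{\Theta_0}$, where $C$ does not depend on $R$,
because the fibres of $\pi$ are compact.

Apply Lemma \ref{power} to $w=\chi\cdot(\beta\circ F)$ and integrate
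along the fibres of $Y\to M$. The triangle inequality for $|\cdot|_g$
and (\ref{beta}) give
$$\int_M\chi f^*\alpha-C\delta\int_M\chi\le
(1+\delta)\int_M|d\chi|+C\delta\int_M\chi ,$$
with $C$ independent of $\delta$. This proves the lemma.
\end{proof}

By mollification, (\ref{main}) also holds for bounded functions
$\chi\ge0$ of bounded variation with compact support. In that case
$\int|d\chi|$ is the total variation.

\subsection{Cancellation of boundaries}

Boundaries which lie over the same submanifold can be made to cancel.

\begin{lemma}\label{cancel}
Let $M,f,\chi$ be as in Lemma \ref{almost}. Let $\iota:L\to X$ be a
holomorphic immersion of a manifold of dimension $k$. Let $S\subset M$
be open, and let $q:S\to L$ be a local biholomorphism. Suppose that
$f=\iota\circ q$ and $\omega_M=f^*\omega$ on $S$. Then in
{\rm(\ref{main})} we can replace $\int_M|d\chi|$ by
$$\int_{M\setminus S}|d\chi|+\int_L|q_*d\chi|,$$
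where $q_*$ is the sum over the fibres of $q$.
\end{lemma}

\begin{proof}
Let $\eps>0$. Choose $S'\Subset S$ with smooth boundary such that
$\int_{S\setminus S'}|d\chi|<\eps$. The set $q(\partial S')$ is compact
and has measure zero. Over its complement, $q|_{S'}$ is a finite
covering. By Vitali's theorem, there are finitely many disjoint closed
coordinate balls $B\subset q(S')\setminus q(\partial S')$ whose preimage
$S''$ in $S'$ satisfies $\int_{S\setminus S''}|d\chi|<2\eps$.

Take slightly larger open balls $B'$, still disjoint. Over $B'$ the
covering consists of sheets $S_1,\dots,S_r$. The restrictions of $\chi$
to these sheets are functions $\chi_1,\dots,\chi_r$ on $B'$. Put
$\chi_B=\sum\chi_i$. It suffices to replace $\int_M|d\chi|$ by
$$Q=\int_{M\setminus S''}|d\chi|+\sum_B\int_B|d\chi_B|,$$
since $Q$ exceeds the quantity in the statement by at most $4\eps$.

Let $J$ be a large integer and $t\in(0,1)$. Let $M_1$ be the disjoint
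union of copies $M^j$ of $M$ and copies $B'^j$ of each $B'$, for
$0\le j\le J'$. Here $J'/J$ is larger than $\chi$ and all the $\chi_B$.
We define $E\subset M_1$ by
$$E\cap M^j=\{\chi>(j+t)/J\}\setminus S'',\qquad
E\cap B'^j=\{\chi_B>(j+t)/J\}\cap B .$$
Over $B'$ we consider the $(r+1)(J'+1)$ sheets formed by the copies of
the $S_i$ and of $B'$.

Triangulate $\partial B$ so finely that each $\chi_i$ oscillates by less
than $1/J$ on each simplex. Let $\Delta$ be a simplex of dimension
$2k-1$ and $z\in\Delta$. The number of sheets in which $E$ contains the
whole outer side of $\Delta$ is $J\chi_B(z)+O(r)$. The same holds for
the inner side. Only $O(r)$ other sheets contain a point of
$\overline E$ over $\Delta$. We cut all the sheets along $\Delta$ and
glue them back by a permutation, matching as many of these outer and
inner sides as possible. We do so for every $\Delta$, and we delete from
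the sheets the points over the $(2k-2)$-skeleton.

Over the complement of the skeleton in $B'$, we have only replaced a
trivial finite covering by another finite covering. The result is
therefore a K\"ahler manifold $M_2$, with a map to $K$ whose defect is
at most $\df(f)$. In $M_2$, the part of the perimeter of $E$ lying over
the spheres $\partial B$ is bounded independently of $J$ and $t$. For
almost every $t$, the remaining part consists of level sets of $\chi$ in
$M\setminus S''$ and of $\chi_B$ in $B$.

The skeleton has real codimension $2$. So we can cut ${\bf1}_E$ off near
it with an arbitrarily small error in $L^1$ and in total variation.
Hence (\ref{main}) applies to ${\bf1}_E$ on $M_2$. We integrate in $t$
and divide by $J$. By the coarea formula,
$$\int_M\chi f^*\alpha\le(1+\delta)\big(Q+O(1/J)\big)
+\delta\int_M\chi .$$
We conclude by letting $J\to\infty$.
\end{proof}

\subsection{Relations between foliations}

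In this paragraph $p\ge1$. We attach to each holomorphic function a
{\it label}, which is just an integer. The same function may be used
with several labels. Labels will serve to choose independent random
translations.

A {\it symbol} at $x\in X$ is an unordered family $u=(u_1,\dots,u_p)$ of
germs of holomorphic functions at $x$, with distinct labels and with
independent differentials at $x$. We put
$$\Omega_u=\bigwedge_{j=1}^p\tfrac i2\,du_j\wedge d\overline{u_j}.$$
A {\it relation} at $x$ is a finite formal sum $\sum_j\nu_j[a_j,v]$ of
symbols $(a_j,v)$ which share $p-1$ labelled germs $v$, such that the
$a_j$ have distinct labels and
$$\nu_j=\pm1,\qquad\sum_j\nu_j\,dd^c|a_j|^2=0\ \mbox{ near }x .$$

We consider finite formal sums $\xi=\sum b_u\otimes[u]$, where the $b_u$
are real covectors at $x$, with the seminorm
$\|\xi\|=\sum|b_u\wedge\Omega_u(x)|$. On real forms with components of
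bidegrees $(p+1,p)$ and $(p,p+1)$, let $|\cdot|_*$ be the norm dual to
$|\cdot|_k$ under the exterior product. If $T$ is smooth, then
$\|dT\|=\int_X|dT|_*$.

\begin{lemma}\label{algebra}
For every $\xi=\sum b_u\otimes[u]$ we have
$$\inf\|\xi+\xi'\|\le\Big|\sum b_u\wedge\Omega_u(x)\Big|_* ,$$
where $\xi'$ runs through the finite sums of terms
$b\otimes(\mbox{relation at }x)$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, the infimum equals $\lambda(\xi)$ for some
linear form $\lambda$ which vanishes on all the $\xi'$ and satisfies
$|\lambda|\le\|\cdot\|$. Fix $b$ and put $Q(u)=\lambda(b\otimes[u])$.
Then $|Q(u)|\le C|\Omega_u(x)|$. Relations with two terms show that
$Q(u)$ does not depend on the labels. So we may use relations with
arbitrary integer coefficients.

Let $(z,v)$ be a symbol, and let $a$ be a germ such that $da(x)$ lies in
the span of $dv(x)$. Since $|z+ma|^2$ is quadratic in $m\in\Zz$, the
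sequence $Q(z+ma,v)$ has vanishing third differences. It is bounded,
hence constant. Thus $Q(u)$ depends only on the covectors
$\zeta_j=du_j(x)$. It does not change when we add to one of them a
combination of the others. We extend $Q$ by $0$ to dependent families.

Fix independent covectors $\zeta_2,\dots,\zeta_p$. Represent the
elements of a complement of their span by linear functions in a chart.
The identities
$$|a+a'|^2+|a-a'|^2=2|a|^2+2|a'|^2,\qquad|ia|^2=|a|^2$$
give relations, once the zero functions are omitted. So, as a function
of $\zeta_1$, $Q$ is locally bounded, is invariant under multiplication
by $i$, and satisfies the parallelogram law. By the argument of Jordan
and von Neumann, it is a hermitian form.

The same holds in each variable. Hence
$Q=H(\zeta_1,\dots,\zeta_p;\overline{\zeta_1},\dots,\overline{\zeta_p})$
for a multilinear form $H$. In a polynomial identity, the $\zeta_j$ and
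the $\overline{\zeta_j}$ can be treated as independent variables. So the
invariance under $\zeta_i\mapsto\zeta_i+c\zeta_j$ shows that $H$ is
alternating in each of its two groups of variables. Therefore
$$\lambda(b\otimes[u])=\Phi(b,\Omega_u(x))$$
for a real bilinear form $\Phi$ on covectors and $(p,p)$-forms. We
extend $\Phi$ complex bilinearly.

We have $\lambda(b\otimes[u])=0$ whenever $b\wedge\Omega_u(x)=0$. Hence
$$\Phi(\zeta_1,\ \zeta_1\wedge\dots\wedge\zeta_p\wedge
\overline{\zeta_1}\wedge\dots\wedge\overline{\zeta_p})=0 .$$
We separate the variables again. For every $(0,p)$-form $\Psi$, we find
that $\Phi(\zeta_0,\zeta_1\wedge\dots\wedge\zeta_p\wedge\Psi)$ is
alternating in $\zeta_0,\dots,\zeta_p$. Together with the conjugate
statement, this says that $\Phi(b,\Omega)$ is a linear function of
$b\wedge\Omega$. So there is a real $(2k-1)$-covector $\eta$ such that
$$\lambda(b\otimes[u])\,\omega^n/n!=b\wedge\Omega_u(x)\wedge\eta .$$
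The bound $|\lambda(b\otimes[u])|\le|b\wedge\Omega_u(x)|$ says that
$\eta$ has norm at most $1$ on the hyperplane $\ker b$ of $\ker du(x)$.
Thus $|\eta|_k\le1$, and the lemma follows.
\end{proof}

\subsection{The case of a smooth current}

We prove Theorem \ref{ineq} for smooth $T$. If $p=0$, it follows from
Lemma \ref{almost} applied to the inclusion of a neighbourhood of
$\supp T$. So let $p\ge1$.

\medskip\noindent{\bf Step 1: decomposition of $T$.}
Let $\chi_0$ be a cut-off equal to $1$ on $\supp T$. It suffices to
treat $\chi_0(T+\eps\omega^p)$ for $\eps>0$. At every point,
$T+\eps\omega^p$ lies in the interior of the cone generated by the forms
$\Omega_u$. By a partition of unity, we can thus suppose that
$$T=\sum_ut_u\Omega_u .$$
The sum is finite, each $u$ is part of a coordinate system on an open
set $U_u\Subset X$, and $t_u\ge0$ is smooth with compact support in
$U_u$. We give different labels to all the functions which occur.

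Fix $\eps>0$. At each point $x$ of $\bigcup\supp t_u$, apply Lemma
\ref{algebra} to $\sum dt_u(x)\otimes[u]$, and extend the covectors in
$\xi'$ to smooth forms. By continuity, the inequality persists on a
small ball around $x$, up to an arbitrarily small error. We combine
finitely many of these balls by a partition of unity, applied to the
$1$-forms themselves. Note also that a real $1$-form with compact
support in a ball is a finite sum of forms $\chi\,d\re h$, with
$\chi\ge0$ and $h$ holomorphic. We obtain the following data:

\begin{itemize}
\item a finite family of symbols $u$ on open sets $U_u\Subset X$, which
contains the original ones (we put $t_u=0$ for the new ones);
\item finitely many relations $\sum_j\nu_{\mu j}[u_{\mu j}]$ between
these symbols, each valid on a ball $U_\mu$ on which every $u_{\mu j}$
is part of a coordinate system;
\item holomorphic functions $h_\mu$ on $U_\mu$, and smooth functions
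$\chi_\mu\ge0$ with compact support in $U_\mu$.
\end{itemize}
They satisfy
\begin{equation}\label{bu}
\sum_u\int|b_u\wedge\Omega_u|\le\|dT\|+\eps,\quad\mbox{where }\
b_u=dt_u+\sum_{u_{\mu j}=u}\nu_{\mu j}\,\chi_\mu\,d\re h_\mu .
\end{equation}

We now take a small number $\ell>0$ and a large integer $N$, and we put
$r=N^{-3}$. The constants $C$ below may depend on the data above, but
not on $\ell$ or $N$.

Let $\Lambda=\Zz+i\Zz$. To the labels we attach independent random
points, uniform in the unit square. Denote by $s(a)$ the point attached
to the label of $a$. For each symbol put
$$L_u=\{z\in U_u:\ Nu_j(z)\in s(u_j)+\Lambda\ \mbox{ for all }j\}.$$
For a $2k$-form $\Psi$ and a $1$-form $b$, the coarea formula gives
\begin{equation}\label{crofton}
\Ee\int_{L_u}\Psi=N^{2p}\int\Psi\wedge\Omega_u,\qquad
\Ee\int_{L_u}\big|b|_{L_u}\big|=N^{2p}\int|b\wedge\Omega_u| .
\end{equation}

\medskip\noindent{\bf Step 2: the walls.}
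Until the end of Step 5 we fix one relation $\sum_{j=1}^m\nu_j[a_j,v]$
and drop the index $\mu$. Choose an open set $U'$ with
$\supp\chi\subset U'\Subset U$. Put $s_j=s(a_j)$ and
$$d_j(z)=\dist(Na_j(z)-s_j,\Lambda).$$
For fixed $z$ the $d_j(z)$ are independent, and $d_j(z)\le t$ has
probability at most $\pi t^2$. Let $Z\subset U$ be the submanifold of
dimension $k+1$ defined by the conditions $Nv_i\in s(v_i)+\Lambda$. Then
$L_{(a_j,v)}\cap U=Z\cap\{d_j=0\}$.

The Weierstrass function $\sigma$ of $\Lambda$ has simple zeros exactly
on $\Lambda$, and $|\sigma(a)|e^{-\pi|a|^2/2}$ is $\Lambda$-periodic.
For $s$ in the unit square, put
$\sigma_s(a)=\sigma(a-s)e^{\pi\overline sa}$. Then
$$|\sigma_s(a)|\asymp\dist(a-s,\Lambda)\,e^{\pi|a|^2/2}$$
with absolute constants. Since $\sum\nu_j|a_j|^2$ is pluriharmonic on
the ball $U$, it equals $\re g$ with $g$ holomorphic. We put
$$F_+=\prod_{\nu_j=1}\sigma_{s_j}(Na_j),\qquad
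F_-=e^{\pi N^2g/2}\prod_{\nu_j=-1}\sigma_{s_j}(Na_j).$$
With $\varphi=\frac\pi2\sum_{\nu_j=1}|a_j|^2$, we have
\begin{equation}\label{size}
|F_\pm|\asymp e^{N^2\varphi}\prod_{\nu_j=\pm1}d_j .
\end{equation}

For $c\in\ell\Zz$ put $h_c=(\re h-c)/\ell$. We keep only the finitely
many $c$ for which $\{|h_c|\le4\}$ meets $\supp\chi$. Let $\zeta$ be a
further independent random variable, uniform on the unit circle. The
wall is
$$W_c=\{z\in Z:\ F_+=\zeta e^{N(h-c)}F_-\}.$$
Almost surely it is a hypersurface of $Z$.

\medskip\noindent{\bf Step 3: volume of the walls.}
Let $w\ge0$ be a smooth function, supported in a fixed compact subset of
$U$, which may depend on the $s_j$. We apply the Poincar\'e--Lelong
formula on $Z$. We average first in $\zeta$, by Jensen's formula, and
then in the $s(v_i)$. This gives
$$\Ee\int_{W_c}w\,\omega^k\le N^{2p-2}\,\Ee\int_U
\big(N^2w\,dd^c\varphi+G\,dd^cw\big)\wedge\Omega_v\wedge\omega^k,$$
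where $G=\log\max(|F_+|,|e^{N(h-c)}F_-|)-N^2\varphi$. By (\ref{size}),
$|G|\le CN+\sum|\log d_j|$.

First take for $w$ a fixed cut-off, equal to $1$ on
$U'\cap\{|h_c|\le5\}$ and supported in $\{|h_c|\le6\}$. These slabs have
bounded overlap, so
\begin{equation}\label{vol1}
\limsup_{N\to\infty}N^{-2p}\sum_c\Ee\vol\big(W_c\cap U'\cap
\{|h_c|\le5\}\big)\le C .
\end{equation}
Next, for $i\ne j$, take a cut-off function of $(d_i^2+d_j^2)/r^2$
multiplied by a fixed cut-off in $U$. Then $|dd^cw|\le CN^2r^{-2}$. A
given point lies in $\supp w$ with probability $O(r^4)$, and at this
point $\Ee(|G|{\bf1}_{\supp w})\le CNr^4$. Hence
\begin{equation}\label{vol2}
\Ee\vol\big(W_c\cap U'\cap\{d_i\le3r,\ d_j\le3r\}\big)
\le CN^{2p+1}r^2 .
\end{equation}

\medskip\noindent{\bf Step 4: flattening the ends of the walls.}
Let $M_c$ be the set of points of $W_c\cap U'\cap\{|h_c|<5\}$ where at
most one of the $d_j$ is $\le r/2$. It is open in $W_c$. What follows
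holds for $N$ large, depending on $\ell$, uniformly in the random
variables.

Let $z_0\in M_c$ with $h_c(z_0)\le-1$. By (\ref{size}), we have
$\prod_{\nu_j=1}d_j(z_0)\le Ce^{-\ell N}$. So there is a unique $j$ with
$\nu_j=1$ such that
\begin{equation}\label{close}
d_j(z_0)\le e^{-\ell N/2},\qquad d_i(z_0)>r/2\quad(i\ne j).
\end{equation}

More generally, let $z_0\in Z\cap U'$ be any point with $h_c(z_0)\le-1$
which satisfies (\ref{close}) for some $j$ with $\nu_j=1$. Let $a_0$ be
the point of $N^{-1}(s_j+\Lambda)$ nearest to $a_j(z_0)$. We use
coordinates $(z',a_j,v)$ on $U$, fixed once and for all for each $j$. On
the polydisc of centre $z_0$ and radius $N^{-5}$ we have $d_i\ge r/4$
for $i\ne j$. There $W_c$ has the equations
$$v=v(z_0),\qquad a_j-a_0=\zeta e^{N(h-c)}\,\frac{(a_j-a_0)F_-}{F_+}.$$
The last expression is holomorphic. By (\ref{size}), its modulus is at
most $Ce^{-\ell N}r^{-m}\le e^{-\ell N/2}$. By Rouch\'e's theorem, $W_c$
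is in this polydisc a single graph
$$a_j=a_0+\gamma(z'),\qquad v=v(z_0),\qquad|\gamma|\le e^{-\ell N/2}.$$
By Cauchy's estimates, the derivatives of $\gamma$ are also
exponentially small near the centre.

Fix a smooth function $\varrho:\Rr\to[0,1]$, equal to $1$ on
$[-5/4,5/4]$ and to $0$ outside $(-3/2,3/2)$. On
$M_c\cap\{h_c\le-1\}$ we define
$$f(z)=\big(z',\ a_0+\varrho(h_c(z))\gamma(z'),\ v\big).$$
We do the same on $M_c\cap\{h_c\ge1\}$, exchanging the roles of $F_+$
and $F_-$. On $M_c\cap\{|h_c|\le1\}$ we put $f(z)=z$. The singular
points of $M_c$ lie in this last set.

Write $\omega=dd^c\varphi_U$ on $U$, and give the regular part of $M_c$
the form $dd^c(\varphi_U\circ f)$. Where $f$ is not the inclusion, it is
exponentially close in $C^2$ to the holomorphic embedding
$z'\mapsto(z',a_0,v)$. So this form is K\"ahler, it is uniformly
comparable to the restriction of $\omega$, and $\df(f)\to0$ as
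$N\to\infty$.

On $S_c=M_c\cap\{|h_c|>3/2\}$ the map $f$ is holomorphic. It defines a
local biholomorphism $q$ from $S_c$ to the disjoint union of the
$L_{(a_j,v)}$. The description by graphs also shows the following. Let
$z_0\in L_{(a_j,v)}\cap\supp\chi$ satisfy $2\le-\nu_jh_c(z_0)\le4$ and
$d_i(z_0)\ge r$ for $i\ne j$. Then $z_0$ has exactly one preimage under
$q$.

\medskip\noindent{\bf Step 5: weights on the walls.}
Let $\kappa_0:[0,+\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,2]$
and to $1$ on $[4,+\infty)$. Put
$$\kappa=\prod_{i<j}\kappa_0\big((d_i^2+d_j^2)/r^2\big).$$
This function is smooth and $|d\kappa|\le CN/r$. On its support, at most
one $d_j$ is less than $r$. It equals $1$ unless two of the $d_j$ are
less than $2r$.

Choose a smooth function $\phi\ge0$, supported in $[-1,1]$, with
$\sum_{i\in\Zz}\phi(t-i)=1$. Let $\psi\ge0$ be the function supported in
$[-4,4]$ such that $\psi'(t)=\phi(t+3)-\phi(t-3)$. On $M_c$ we take the
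weight
$$w_c=\big(\ell\,\psi(h_c)\,\kappa\chi\big)\circ f .$$
It has compact support in $M_c$, because $f$ moves points by an
exponentially small amount. We have $dw_c=A_c+B_c$, with
$$A_c=f^*\big(\psi'(h_c)\,\kappa\chi\,d\re h\big),\qquad
B_c=\ell f^*\big(\psi(h_c)\,d(\kappa\chi)\big).$$
The form $A_c$ is supported in $S_c$. By the end of Step 4 and the
choice of $\phi$,
\begin{equation}\label{push}
\sum_cq_*A_c=\nu_j\,\kappa\chi\,d\re h\qquad\mbox{on }L_{(a_j,v)} .
\end{equation}
On $L_{(a_j,v)}$ we have $\kappa=1$ unless $d_i<2r$ for some $i\neq j$.
Since $s_i$ is independent of $L_{(a_j,v)}$, this gives
\begin{equation}\label{kappa}
\Ee\int_{L_{(a_j,v)}}(1-\kappa)\chi\le CN^{2p}r^2 .
\end{equation}
Finally, $(N/r)\,N^{2p+1}r^2=N^{2p-1}$. So (\ref{vol1}) and
(\ref{vol2}) give
\begin{equation}\label{error}
\limsup_{N\to\infty}N^{-2p}\,\Ee\sum_c\int_{M_c}(w_c+|B_c|)\le C\ell .
\end{equation}

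\medskip\noindent{\bf Step 6: conclusion.}
Let $L$ be the disjoint union of all the $L_u$. Let $M$ be the disjoint
union of $L$ and of the regular parts of the $M_c$, for all the
relations. Let $S\subset M$ be the union of $L$ and of the $S_c$. On
$L$, the map $f$ is the inclusion and $q$ is the identity. We use the
weight $w$ equal to $t_u$ on $L_u$ and to $w_c$ on $M_c$.

The singular set of $M_c$ has zero Hausdorff measure of dimension
$2k-1$, and the volume of $W_c$ in a ball of radius $t$ is $O(t^{2k})$.
So we can cut $w$ off near this set with an arbitrarily small error in
$W^{1,1}$. Thus, for any $\delta>0$ and for $N$ large, Lemma
\ref{cancel} gives
$$\int_Mwf^*\alpha\le(1+\delta)\Big(\int_{M\setminus S}|dw|
+\int_L|q_*dw|\Big)+\delta\int_Mw .$$
By (\ref{push}), the form $q_*dw$ equals $b_u$ on $L_u$, up to the terms
estimated in (\ref{kappa}) and (\ref{error}). On $M\setminus S$, only
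the $B_c$ contribute to $dw$. We take expectations, divide by $N^{2p}$
and let $N\to\infty$. By (\ref{bu}) and (\ref{crofton}),
$$\langle T,\alpha\rangle-C\ell\le(1+\delta)(\|dT\|+\eps+C\ell)
+\delta(\|T\|+C\ell).$$
We let $\ell\to0$, and then $\delta,\eps\to0$. This proves the theorem
for smooth $T$.

\subsection{The general case}\label{general}

We may suppose that $\|dT\|<+\infty$. Take the objects of paragraph
\ref{kernel}, with $K$ a compact neighbourhood of $\supp T$. Put
$$T_\eps=\pr_{2*}\big(\beta\,\Theta_\eps^n\wedge\pr_1^*T\big).$$
For small $\eps$, the kernel $\beta\Theta_\eps^n$ is smooth and strongly
positive. So $T_\eps$ is a smooth strongly positive form with compact
support. By $(*)$, as $\eps\to0$ it converges, on continuous test forms,
to $\pi_*(\beta\Theta_0^n)\,T$. The function $\pi_*(\beta\Theta_0^n)$
lies between $1-\delta$ and $1$.

Let $\eta$ be smooth with $|\eta|_k\le1$. We may suppose that it only
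has components of bidegrees $(k,k-1)$ and $(k-1,k)$, so that
$|\eta|\le C$. Since $\Theta_\eps$ is closed,
$$\langle T_\eps,d\eta\rangle=
\big\langle T,d\pi_*(\beta\Theta_\eps^n\wedge\pr_2^*\eta)\big\rangle
-\big\langle T,\pi_*(d\beta\wedge\Theta_\eps^n\wedge\pr_2^*\eta)
\big\rangle .$$
At a point $(x,y)$, let $\eta_y$ be the parallel transport of
$\eta(\exp_x\eps y)$ to $x$. Then $|\eta_y|_k\le1$. By $(*)$, we have
$\pr_2^*\eta=\pi^*\eta_y+o(1)$, uniformly in $\eta$. Therefore
$|\pi_*(\beta\Theta_\eps^n\wedge\pr_2^*\eta)|_k\le1+o(1)$ on $K$. By
(\ref{beta}), the second term is at most $(C\delta+o(1))\|T\|$. So
$$\limsup_{\eps\to0}\|dT_\eps\|\le\|dT\|+C\delta\|T\|,$$
with $C$ independent of $\delta$. We apply the smooth case to $T_\eps$,
and let $\eps\to0$ and then $\delta\to0$. Theorem \ref{ineq} is proved.

\section{Proof of Theorems \ref{approx} and \ref{ahlfors}}

\subsection{Proof of the approximation theorem}

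Let $X_0\Subset X$ be an open neighbourhood of $\supp T$. Let
$\mathcal M$ be the dual of the space of continuous real $(k,k)$-forms
on $\overline{X_0}$, with its weak-$*$ topology. Let
$\mathcal C\subset\mathcal M\times\Rr$ be the closure of the set of
pairs
$$(c\,f_*[D],\,b),\qquad c>0,\quad f(D)\subset X_0,\quad
b\ge c\vol(f(\partial D)).$$
A finite disjoint union of pieces is a piece, so $\mathcal C$ is a
convex cone.

Suppose that $(T,\|dT\|)\notin\mathcal C$. By the Hahn--Banach theorem,
there are a continuous form $\alpha$ and a number $\lambda$ such that
$\langle S,\alpha\rangle\le\lambda b$ for all $(S,b)\in\mathcal C$,
while $\langle T,\alpha\rangle>\lambda\|dT\|$. Necessarily
$\lambda\ge0$. Increasing it slightly, we may suppose that $\lambda>0$.
Then $\alpha/\lambda$ contradicts Theorem \ref{ineq} on $X_0$.

So $(T,\|dT\|)\in\mathcal C$. The mass is continuous on positive
currents, and bounded subsets of $\mathcal M$ are metrizable. We
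therefore get a sequence such that $c_jf_{j*}[D_j]\to T$, the masses
converge, and $\limsup c_j\vol(f_j(\partial D_j))\le\|dT\|$. The reverse
inequality for the lower limit follows from the semicontinuity of
$\|dT\|$.

\subsection{Construction of the manifold $V$}

We need to join pieces together. This is the classical attachment of
handles of index one (see \cite{El}, \cite{FS}).

\begin{lemma}\label{handle}
Suppose that $X$ is connected. Let $(A,f)$ be a piece, with
$A=\{\tau\le r\}$, where $\tau$ is strictly psh near $A$ and $r$ is a
regular value. Then there are:
\begin{itemize}
\item a connected Stein manifold $\Omega$ which contains a neighbourhood
of $A$;
\item a holomorphic map $\Omega\to X$, as close to $f$ as we wish in
$C^1(A)$;
\item a smooth strictly psh exhaustion of $\Omega$, equal to $\tau$ near
$A$ and larger than $r$ outside $A$.
\end{itemize}
\end{lemma}

\begin{proof}
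Let $A'=\{\tau\le r'\}$ with $r'$ slightly larger than $r$. To join two
components of $A'$, choose a boundary point on each. Near these points
take coordinates in which the components are strictly convex, lie in
$\{\re z_1\le-1\}$ and $\{\re z_1\ge1\}$, and in which the chosen points
are $(\mp1,0,\dots,0)$. Glue in a thin neighbourhood of the segment
between these points. After finitely many such operations, we have a
complex manifold containing a connected compact set $\Sigma$, which is
the union of $A'$ and of disjoint segments.

The set $\Sigma$ is holomorphically convex and has a basis of Stein
neighbourhoods. A map to $X$ which is holomorphic near $A'$ and smooth
on the segments is a uniform limit on $\Sigma$ of maps holomorphic near
$\Sigma$. For these two facts see \cite{El} and
\cite[Theorems 3.1 and 3.2]{Fo}. We extend $f$ along the segments by
paths in $X$ and take such an approximation.

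We also extend $\tau$ smoothly, with $\tau>r$ on the segments. Add a
large multiple of the squared distance to the segments, cut off near
their ends. As the segments are totally real, the extension becomes
strictly psh near $\Sigma$. Let $\Omega$ be a small connected Stein
neighbourhood of $\Sigma$. Then $A$ is a compact sublevel set of a psh
function on $\Omega$, so it is $\mathcal O(\Omega)$-convex. By
\cite[Theorem 5.1.6]{Ho}, there is a smooth strictly psh exhaustion
$\varphi$ of $\Omega$, negative on $A$ and positive outside a small
neighbourhood of $A$. For $C$ large, we take a regularized maximum of
$\tau$ and $r+C\varphi$ on a slightly larger neighbourhood, and
$r+C\varphi$ elsewhere.
\end{proof}

We now prove Theorem \ref{ahlfors}. The positive currents of mass $1$
form a compact metrizable space, on which we fix a distance. Choose a
countable dense subset of the set of closed strongly positive ones, and
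a sequence $(T_j)_{j\ge1}$ in which each of its elements occurs
infinitely often. We say that a piece $(A,f)$ is {\it $j$-good} if
$$\dist\Big(\frac{f_*[A]}{\vol(f(A))},T_j\Big)<\frac1j
\qquad\mbox{and}\qquad\frac{\vol(f(\partial A))}{\vol(f(A))}<\frac1j .$$
Such pieces exist by Theorem \ref{approx}. The condition is stable under
small $C^1$ perturbations of $A$ and $f$.

We construct by induction connected Stein manifolds $\Omega_j$, strictly
psh exhaustions $\tau_j>0$, nondegenerate holomorphic maps
$f_j:\Omega_j\to X$ and numbers $r_j$. We start with a small ball
$\Omega_0$ of dimension $k$ embedded in $X$, any $\tau_0$, and $r_0=1$.

Suppose that step $j$ is done. Choose $c_j>r_j$ so large that
$\{\tau_j\le r_j\}$ lies in one component of $B_j=\{\tau_j<c_j\}$, and
such that $r_{j+1}=c_j+1$ is a regular value of $\tau_j$. Let $A$ be the
disjoint union of the piece $(\{\tau_j\le r_{j+1}\},f_j)$ and of many
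copies of a $(j+1)$-good piece $D=\{\rho\le0\}$. With enough copies, $A$
is $(j+1)$-good. We extend $\tau_j$ to the copies of $D$ by
$r_{j+1}+\eps\rho$, with $\eps>0$ so small that this function exceeds
$c_j$. Lemma \ref{handle} gives $\Omega_{j+1}$, $\tau_{j+1}$ and
$f_{j+1}$, with
$$\{\tau_{j+1}\le r_{j+1}\}=A,\qquad\{\tau_{j+1}<c_j\}=B_j,\qquad
\tau_{j+1}=\tau_j\ \mbox{ on }B_j .$$

The increasing union $V$ of the $B_j$ is connected. The $\tau_j$ define
a strictly psh exhaustion $\tau$ of $V$, so $V$ is Stein. We choose the
successive approximations so close that the $f_j$ converge locally
uniformly to a map $f:V\to X$ for which every $(\{\tau\le r_j\},f)$,
$j\ge1$, is $j$-good. A small perturbation in the strong $C^2$ topology
makes $\tau$ a Morse function and preserves these properties. Every
closed strongly positive current of mass $1$ is the limit of a
subsequence of $(T_j)$. This proves Theorem \ref{ahlfors}.

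\section{Two particular cases}

When $X$ is projective, the approximation can be done with portions of
algebraic subvarieties. This is the form of our result which is closest
to Demailly's conjecture. It applies in particular to the currents of
\cite{BH} and \cite{AB}.

\begin{corollary}
If $X$ is projective, the pieces in Theorem \ref{approx} can be chosen
so that each $f_j(D_j)$ lies in an algebraic subset of dimension $k$.
\end{corollary}

\begin{proof}
We use a theorem of Demailly, Lempert and Shiffman
\cite[Corollary 1.7]{DLS}. A holomorphic map from a Stein manifold of
dimension $k$ to $X$ is, on each relatively compact domain, a uniform
limit of holomorphic maps whose images lie in algebraic subvarieties of
dimension at most $k$. We apply it to $f_j$ on a Stein neighbourhood of
each component of $D_j$.
\end{proof}

The second case is that in which $\alpha$ is a multiple of $\omega^k$.
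If $\omega$ has a bounded primitive, as in Gromov's K\"ahler
hyperbolicity \cite{Gr}, then complex submanifolds satisfy a linear
isoperimetric inequality, by Stokes' formula. Conversely, every such
inequality comes from a bounded form, with the same constant.

\begin{corollary}
Let $X$ be a K\"ahler manifold and $I>0$. The following are equivalent.
\begin{itemize}
\item[(i)] Every piece of dimension $k$ satisfies
$\vol(f(D))\le I\vol(f(\partial D))$.
\item[(ii)] Every strongly positive current $T$ of bidimension $(k,k)$
with compact support satisfies $\|T\|\le I\|dT\|$.
\item[(iii)] There is a bounded measurable real form $\eta$ of degree
$2k-1$, with $|\eta|_k\le I$, such that the current $d\eta-\omega^k/k!$
is nonnegative on strongly positive test forms.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem \ref{ineq} with $\alpha=\omega^k/(I\,k!)$ shows that (i) implies
(ii). The converse is clear. Condition (iii) gives (ii) for smooth $T$,
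and then for all $T$ by the regularization of paragraph \ref{general}.

Suppose (ii). For an integrable real form $\Psi$ with components of
bidegrees $(p+1,p)$ and $(p,p+1)$, put
$$Q(\Psi)=\inf_T\Big(I\int_X|\Psi+dT|_*-\|T\|\Big),$$
where $T$ runs through the strongly positive test forms of bidegree
$(p,p)$. By (ii), $|Q(\Psi)|\le I\int|\Psi|_*$, and $Q$ is sublinear.
Take a linear form $\lambda\le Q$. We can write
$\lambda(\Psi)=\int\eta\wedge\Psi$ with $|\eta|_k\le I$. Moreover
$\lambda(-dT)\le Q(-dT)\le-\|T\|$, that is,
$\langle d\eta,T\rangle\ge\|T\|$. This is (iii).
\end{proof}

\end{document}
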